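\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\pt}{\operatorname{pt}}
\newcommand{\tX}{\widetilde X}

\begin{document}

\title{Semisimple quantum cohomology \\ and the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

A compact connected symplectic manifold will be called {\em semisimple} if its
big quantum cup-product is generically semisimple. Givental \cite{G}
conjectured a formula expressing all Gromov--Witten invariants of such a
manifold through those of genus $0$, and Teleman \cite{T} proved it. What
remains unknown is which manifolds the formula applies to.

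For projective manifolds the expected answer is Dubrovin's \cite{D}: those with
a full exceptional collection. This is open, but several necessary conditions
are established. A semisimple projective manifold has only diagonal Hodge
numbers \cite{HMT}, so its Todd genus is $1$. It is rationally connected (an
observation of Galkin, see \cite[Proposition 2.2]{LZZ}), and therefore simply
connected \cite{C}. The proofs use Hodge theory and complex geometry. For
symplectic manifolds the vanishing of odd cohomology survives, but these
arguments give neither the Todd genus nor simple connectivity.

\medskip

In this paper we replace Hodge theory by Gromov--Witten theory of genus $1$.
The main point is that {\em semisimplicity passes to covering spaces}. The
genus $1$ case of Givental's formula can then be applied to all coverings at
once, and this restricts the fundamental group. We prove the following for a
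semisimple symplectic manifold $X$ of dimension $2n>0$, with universal covering
$\tX$.

\smallskip

\noindent (1) The group $\pi_1(X)$ is finite, and every connected covering of
$X$ is semisimple. In particular $\tX$ has no odd rational cohomology.

\smallskip

\noindent (2) For every $g\neq 1$ in $\pi_1(X)$, the polynomial
$\sum_k \tr (g\,|\,H^{2k}(\tX,\QQ))\,y^k$ is divisible by $(1-y)^4$.

\smallskip

\noindent (3) If $\dim X\leq 6$, then $X$ is simply connected and has Todd
genus $1$.

\smallskip

\noindent No monotonicity, group action or integrable complex structure is
assumed.

Some ingredients are old. Finiteness of $\pi_1$ is a symplectic version of
Campana's argument \cite{C}. The test for semisimplicity by the quantum Euler
class is due to Abrams \cite{A}. Our Theorem 1 is modelled on the trace axiom
for $G$-Frobenius algebras \cite{K}, in the case where all twisted sectors are
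empty. The Proposition of Section 3 follows from work of Dubrovin and Zhang
\cite{DZ}, and the Todd genus in (3) is an immediate consequence of it. The
statements about coverings and about simple connectivity are, as far as we
know, new.

These results fall short of a description of semisimple manifolds. They do not
decide Dubrovin's conjecture, and in dimension $8$ and higher we prove simple
connectivity only under additional topological hypotheses.

\section{Definitions and examples}

\subsection{Gromov--Witten invariants.}

Cohomology has rational coefficients. Let $X$ be a compact connected symplectic
manifold of dimension $2n>0$, with a compatible almost complex structure. For
$d\in H_2(X,\ZZ)/\text{torsion}$, let $X_{g,k,d}$ be the space of stable maps
of genus $g$ and degree $d$ with $k$ marked points. Its virtual fundamental
class is a linear functional on its \v Cech cohomology \cite{FO,HS}. The
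Novikov ring $\Lambda$ consists of the series $\sum c_dq^d$, $c_d\in\QQ$,
having finitely many terms below each bound on the symplectic area. We use two
standard properties of virtual classes.

\smallskip

(i) {\em The Kontsevich--Manin axioms} \cite{KM,FO,H}. The invariants form a
cohomological field theory with unit and satisfy the dimension and divisor
axioms. In genus $1$ and degree $0$, the virtual class on $X\times\M_{1,k}$ is
Poincar\'e dual to $c_n-\lambda_1c_{n-1}$, where $c_i=c_i(TX)$.

\smallskip

(ii) {\em Compatibility with coverings.} Let $p:Y\to X$ be a finite connected
Galois covering with group $G$, carrying the pulled-back structures. Write
$Y_{g,k,d}$ for the union of the spaces of stable maps to $Y$ over all degrees
projecting to $d$. The stable maps to $X$ which lift to $Y$ form an open and
closed subspace $X'_{g,k,d}\subset X_{g,k,d}$. For every cohomology class
$\alpha$ on $X_{g,k,d}$,
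\begin{equation}\label{cover}
\int_{[Y_{g,k,d}]}p^*\alpha=|G|\int_{[X'_{g,k,d}]}\alpha .
\end{equation}
Indeed, liftability is a homotopy condition, and a lift satisfies the same
(perturbed) Cauchy--Riemann equation as the map below it. Thus the lifts of the
maps in a Kuranishi chart for $X'_{g,k,d}$ form a Kuranishi chart for
$Y_{g,k,d}$. It is a $G$-covering of the former, with the pulled-back
obstruction bundle and section. We need (\ref{cover}) only for $g=0,1$.

\subsection{The quantum Euler class.}

Let $t$ be the general element of $H^{even}(X)$. The genus $g$ potential and
the quantum product $\bullet$ on $H^*(X)\otimes\Lambda[[t]]$ are given by
\[
F^g(t)=\sum_{k,d}\frac{q^d}{k!}\langle t,\dots,t\rangle_{g,k,d},\qquad
(a\bullet b,c)=\sum_{k,d}\frac{q^d}{k!}
\langle a,b,c,t,\dots,t\rangle_{0,3+k,d},
\]
where $(\cdot,\cdot)$ is the Poincar\'e pairing. The ring $\Lambda[[t]]$ is a
domain. Let $K$ be an algebraic closure of its field of fractions, and let
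$A_X$ be the supercommutative Frobenius algebra $(H^*(X)\otimes K,\bullet)$.
The manifold $X$ is {\em semisimple} if the even part of $A_X$ has no non-zero
nilpotents.

The {\em quantum Euler class} $e_X\in H^{even}(X)\otimes\Lambda[[t]]$ is
defined by
\begin{equation}\label{euler}
(e_X,a)=\str (a\,\bullet)\quad\text{for all } a\in H^*(X).
\end{equation}

\medskip

{\bf Lemma 1} (see \cite{A,HMT}). {\em Let $A$ be a finite-dimensional
supercommutative Frobenius algebra over $K$ with an even pairing, and define
$e$ by (\ref{euler}). The following are equivalent:

(a) $A^{even}$ has no non-zero nilpotents;

(b) $A^{odd}=0$ and $A\cong K\times\dots\times K$;

(c) $e$ is invertible.}

\medskip

{\em Proof.} Let $x\ne0$ be odd. There is an odd $y$ with $(xy,1)\neq0$, and
then $xy$ is a non-zero even element of square zero. Hence (a) implies (b).
Under (b), the component of $e$ along a primitive idempotent $\epsilon$ is
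$1/(\epsilon,1)$, which gives (c). Assume (c), and let $x$ be even and
nilpotent. For every even $a$ the element $xa$ is nilpotent, so
$(ex,a)=\str(xa\,\cdot)=0$. Thus $ex=0$ and $x=0$. \qed

\medskip

Consequently $X$ is semisimple exactly when the series
$\det(e_X\bullet)\in\Lambda[[t]]$ is non-zero. It is enough to check this after
some specialization of the variables $q$ and $t$.

\medskip

{\em Example 1.} The manifolds for which the higher genus formula is first
derived in \cite{G} carry Hamiltonian torus actions with isolated fixed points.
A generic component of the moment map is a Morse function with even indices, so
they are simply connected. A general semisimple manifold comes with no such
function.

\medskip

{\em Example 2.} The quantum cohomology of any symplectic blow-up at a point
has a field as a direct factor \cite{U}. Blowing up does not change the
fundamental group, so the presence of some simple factors does not restrict
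$\pi_1$.

\section{Computation on covering spaces}

The two geometric arguments of this section have the same shape. A map from a
space of stable maps lifts to a non-compact manifold, and there a cohomology
class of top degree vanishes.

\subsection{Spheres.}

\mbox{}\medskip

{\bf Lemma 2.} {\em The fundamental group of a semisimple manifold is finite.}

\medskip

{\em Proof.} Let $Z\to X\times X$ be the covering whose fiber over $(x,y)$ is
the set of homotopy classes of paths from $x$ to $y$. Thus
$Z=(\tX\times\tX)/\pi_1(X)$. A nodal curve of genus $0$ is simply connected, so
a stable map determines a homotopy class of paths between the images of its
first two marked points. This lifts $(\ev_1,\ev_2):X_{0,k,d}\to X\times X$
continuously to $Z$.

If $\pi_1(X)$ is infinite, then $Z$ is a connected non-compact manifold of
dimension $4n$, and $H^{4n}(Z)=0$. Therefore $\ev_1^*[\pt]\,\ev_2^*[\pt]=0$ on
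every $X_{0,k,d}$, and $[\pt]\bullet[\pt]=0$. So $X$ is not semisimple. \qed

\subsection{Tori.}

In this subsection $X$ need not be semisimple. Let $p:Y\to X$ be a finite
connected Galois covering with group $G$. Denote by
$\ct:X_{1,1+k,d}\to\M_{1,1}$ the map which forgets the map to $X$ and the last
$k$ marked points, and then stabilizes. Let $\eta\in H^2(\M_{1,1})$ be the
class with integral $1$.

\medskip

{\bf Lemma 3.} {\em The class $\ct^*\eta$ vanishes on the complement of
$X'_{1,1+k,d}$ in $X_{1,1+k,d}$.}

\medskip

{\em Proof.} Let $\mathcal H$ be the upper half-plane, and put
\[
N^\circ=\bigl(\mathcal H\times\operatorname{Hom}(\ZZ^2,G)\bigr)/
\bigl(SL_2(\ZZ)\times G\bigr),
\]
where $G$ acts by conjugation. This is a finite union of modular curves. Its
points are elliptic curves $C_0$ together with a conjugacy class of
homomorphisms $\varphi:\pi_1(C_0)\to G$. Let $\overline N$ be the compact
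Riemann surface obtained by adding the cusps, and $j$ its projection to the
coarse space of $\M_{1,1}$. The cusps correspond to the orbits of pairs
$(\varphi,\pm v)$, where the primitive vector $v\in\ZZ^2$ is the vanishing
cycle. Let $N\subset\overline N$ be the union of $N^\circ$ and of those cusps
at which $\varphi(v)=1$.

We construct a map $\psi:X_{1,1+k,d}\to N$ with $j\circ\psi=\ct$. Let
$f:C\to X$ be a stable map, and $C_0$ its image in $\M_{1,1}$. The contraction
$C\to C_0$ collapses trees of spheres, so it induces an isomorphism of
fundamental groups. The monodromy of the covering $f^*Y$ is thus a conjugacy
class of homomorphisms $\pi_1(C_0)\to G$. If $C_0$ is smooth, this is a point
of $N^\circ$. If $C_0$ is nodal, then $\pi_1(C_0)=\ZZ^2/\ZZ v$, and we obtain a
cusp with $\varphi(v)=1$.

The map $\psi$ is continuous. Indeed, if $f':C'\to X$ is close to $f$ in the
Gromov topology, there is a map $\kappa:C'\to C$ collapsing the vanishing
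cycles such that $f'$ is uniformly close to $f\circ\kappa$. These two maps are
homotopic, so the monodromy of $f'$ is that of $f$ composed with $\kappa_*$.
This, together with closeness of the moduli of the curves, is the condition for
$\psi(f')$ to be near $\psi(f)$.

A stable map lifts to $Y$ exactly when $\varphi$ is trivial. A non-trivial
$\varphi$ is non-trivial on one of the two basis vectors of $\ZZ^2$, so its
component of $\overline N$ has a cusp outside $N$. Hence $\psi$ sends the maps
which do not lift into non-compact components of $N$. On these components
$H^2=0$, and therefore $\ct^*\eta=\psi^*j^*\eta$ vanishes. \qed

\medskip

Specialize the quantum product of $Y$ by taking $p^*t$ as its parameter and by
sending each Novikov monomial $q^{d}$ to $q^{p_*d}$. This makes sense because
$p_*$ preserves areas. We obtain a Frobenius algebra $B=H^*(Y)\otimes K$, on
which $G$ acts by automorphisms preserving the pairing. Its Euler class $e_B$
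is the specialization of $e_Y$.

\medskip

{\bf Theorem 1.} {\em For every finite connected Galois covering $p:Y\to X$ of
a compact symplectic manifold, $p^*$ is an isomorphism of $A_X$ onto the
subalgebra $B^G$, and $e_B=p^*e_X$.}

\medskip

{\em Proof.} As a linear map, $p^*$ identifies $H^*(X)$ with $H^*(Y)^G$ and
multiplies the pairing by $|G|$. All stable maps of genus $0$ lift to $Y$, so
(\ref{cover}) gives
\[
(p^*a\bullet p^*b,\,p^*c)=|G|\,(a\bullet b,c)=(p^*(a\bullet b),\,p^*c).
\]
The element $p^*a\bullet p^*b$ is invariant, and the pairing is non-degenerate
on invariants. Hence $p^*$ is multiplicative.

Restricting the genus $1$ class of the cohomological field theory to the nodal
point of $\M_{1,1}$ and using the gluing axiom, we have for even $a$
\begin{equation}\label{torus}
\str(a\,\bullet\,|\,A_X)=\sum_{k,d}\frac{q^d}{k!}\int_{[X_{1,1+k,d}]}
\ct^*\eta\ \ev_1^*a\ \ev_2^*t\cdots\ev_{k+1}^*t .
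\end{equation}
The same formula holds for $Y$. By Lemma 3, only $X'_{1,1+k,d}$ contributes to
(\ref{torus}). Now (\ref{cover}) yields
\begin{equation}\label{trace}
\str(p^*a\,\bullet\,|\,B)=|G|\,\str(a\,\bullet\,|\,A_X).
\end{equation}
In other words, $(e_B,p^*a)=(p^*e_X,p^*a)$ for all even $a$. Both $e_B$ and
$p^*e_X$ are even and invariant, so they coincide. \qed

\subsection{Semisimplicity of coverings.}

\mbox{}\medskip

{\bf Theorem 2.} {\em Let $X$ be semisimple. Then $\pi=\pi_1(X)$ is finite, and
every connected covering of $X$ is semisimple and has no odd cohomology. For
$Y=\tX$, the group $\pi$ permutes the primitive idempotents of $B$ freely.}

\medskip

{\em Proof.} Finiteness is Lemma 2. Take $Y=\tX$ in Theorem 1. Since $e_X$ is
invertible, so is $e_B=p^*e_X$. By Lemma 1, the algebra $B$ is purely even and
is a product of copies of $K$.

A connected covering has the form $X_1=\tX/H$ with $H\subset\pi$. Apply Theorem
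1 to $\tX\to X_1$, and specialize the variables of $X_1$ to those of $X$. The
specialized quantum algebra of $X_1$ is then the subalgebra $B^H$, which has no
nilpotents. By Lemma 1, the series $\det(e_{X_1}\bullet)$ has a non-zero
specialization. Hence $X_1$ is semisimple and $H^{odd}(X_1)=0$.

Finally, a primitive idempotent $\epsilon$ of $A_X=B^\pi$ is the sum of one
orbit of primitive idempotents of $B$. The size of this orbit is the trace of
$\epsilon$ on $B$, which equals $|\pi|$ by (\ref{trace}). \qed

\section{Application of the genus one formula}

\subsection{Betti numbers and Chern numbers.}

Let $\mu$ be the operator acting on $H^{2k}(X)$ as multiplication by $k-n/2$.

\medskip

{\bf Proposition} (cf.\ \cite{DZ}). {\em For a semisimple manifold $X$,}
\begin{equation}\label{LW}
\tr\mu^2=\sum_k\Bigl(k-\frac n2\Bigr)^2b_{2k}(X)
=\int_X\Bigl(\frac{n}{12}\,c_n+\frac16\,c_1c_{n-1}\Bigr).
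\end{equation}

\medskip

For K\"ahler manifolds with only diagonal Hodge numbers, (\ref{LW}) is the
identity of Libgober and Wood \cite{LW}, which comes from the Riemann--Roch
formula. We recall its derivation from the genus $1$ potential, to make clear
that neither a complex structure nor convergence is needed.

\medskip

{\em Proof.} The field $K$ is algebraically closed of characteristic $0$ and
has the cardinality of the continuum, so we may identify it with $\CC$. Expand
the Gromov--Witten classes at $t+s$ in powers of new variables $s$, regarding
$q$ and $t$ as constants. By the dimension and divisor axioms, we obtain a
semisimple cohomological field theory with unit which is homogeneous of
conformal dimension $n$ with respect to the Euler field
\[
E=\Bigl(1-\frac n2-\mu\Bigr)(t+s)+c_1 .
\]
Let $u_1,\dots,u_r$ be its canonical coordinates, normalized by
$E=\sum u_i\partial_i$. Here $r=\dim H^*(X)=\int_Xc_n$. Put
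$\Delta_i=1/(\partial_i,\partial_i)$ and $U=\operatorname{diag}(u_i)$. Let $W$
be the antisymmetric matrix of $1$-forms which represents the flat connection
$\nabla$ in the orthonormal frame $f_i=\Delta_i^{1/2}\partial_i$.

The result we quote is the following. There is a unique series
$R=1+R_1z+R_2z^2+\cdots$ satisfying
\begin{equation}\label{R}
(d+W)R_{k-1}=[dU,R_k],\qquad E(R_k)=-kR_k .
\end{equation}
The matrix $R_1$ is symmetric, and
\begin{equation}\label{F1}
dF^1=\sum_i\Bigl(\frac12(R_1)_{ii}\,du_i+\frac{d\Delta_i}{48\Delta_i}\Bigr).
\end{equation}
For (\ref{R}) see \cite[Section 1.3]{G}. Formula (\ref{F1}) is the genus $1$
case \cite[Example 6]{G} of Givental's formula. It is proved in \cite{DZ}, and
is also a special case of \cite[Theorem 1]{T}.

The Lie derivative along $E$ multiplies the metric by $2-n$, and
$[E,\partial_i]=-\partial_i$. Hence $E(\Delta_i)=n\Delta_i$ and
$[E,f_i]=(n/2-1)f_i$. It follows that
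$\nabla_Ef_i=[E,f_i]+\nabla_{f_i}E=-\mu f_i$. Thus $V=W(E)$ is the matrix of
$-\mu$. Evaluating (\ref{R}) on $E$ for $k=1,2$ gives
\[
V=[U,R_1],\qquad (V-1)R_1=[U,R_2].
\]
The diagonal of the second equation reads
$(R_1)_{ii}=\sum_jV_{ij}(R_1)_{ji}$. Since $V$ is antisymmetric and $R_1$ is
symmetric,
\[
\sum_iu_i(R_1)_{ii}=\frac12\sum_{i,j}(u_i-u_j)(R_1)_{ij}V_{ij}
=\frac12\sum_{i,j}V_{ij}^2=-\frac12\tr\mu^2 .
\]
Substitution into (\ref{F1}) gives $E(F^1)=-\frac14\tr\mu^2+\frac{nr}{48}$.

On the other hand, $X_{1,k,d}$ has complex virtual dimension $c_1(d)+k$.
Together with the divisor axiom, this shows that $E$ annihilates the part of
$F^1$ of each degree $d\neq0$. The part of degree $0$ is
$-\frac1{24}\int_Xc_{n-1}(t+s)$. Therefore
$E(F^1)=-\frac1{24}\int_Xc_1c_{n-1}$. Comparison of the two expressions proves
(\ref{LW}). \qed

\subsection{The fundamental group.}

The right-hand side of (\ref{LW}) is multiplied by the degree when we pass to a
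covering, whereas $b_0$ stays equal to $1$. By Theorem 2, the identity
nevertheless holds for every covering. For $g\in\pi_1(X)$ put
\[
L_g(y)=\sum_{k=0}^n\tr\bigl(g\,|\,H^{2k}(\tX)\bigr)\,y^k=1+\dots+y^n .
\]

\medskip

{\bf Theorem 3.} {\em If $X$ is semisimple and $g\neq1$, then $L_g(y)$ is
divisible by $(1-y)^4$.}

\medskip

{\em Proof.} Put $m_i(g)=\tr(g\mu^i\,|\,H^*(\tX))$, so that
\[
e^{-nx/2}L_g(e^x)=\sum_i m_i(g)\frac{x^i}{i!} .
\]
We have to show that $m_i(g)=0$ for $i\leq3$.

The representations $H^{2k}(\tX)$ are defined over $\QQ$. Hence the trace of
$g$ on each of them depends only on the cyclic group generated by $g$. In
particular $g$ and $g^{-1}$ have the same traces, and Poincar\'e duality gives
$m_1(g)=m_3(g)=0$. Since $\tX$ has no odd cohomology, $m_0(g)$ is the Lefschetz
number of $g$. It vanishes because $g$ has no fixed points.

Let $H\subset\pi_1(X)$ be a subgroup. By Theorem 2 we may apply (\ref{LW}) both
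to $\tX/H$ and to $\tX$. Their Chern numbers differ by the factor $|H|$, so
\[
\frac1{|H|}\sum_{h\in H}m_2(h)=\tr\bigl(\mu^2\,|\,H^*(\tX/H)\bigr)
=\frac1{|H|}\,m_2(1).
\]
Thus the sum of $m_2(h)$ over $h\in H\setminus\{1\}$ is zero. Take
$H=\langle g\rangle$ and argue by induction on the order of $g$. The terms for
which $h$ generates a proper subgroup vanish, and all the remaining terms are
equal to $m_2(g)$. Hence $m_2(g)=0$. \qed

\medskip

{\bf Theorem 4.} {\em A semisimple symplectic manifold of dimension at most $6$
is simply connected and has Todd genus $1$. In dimension $6$ it satisfies
$b_3=0$ and $\int_Xc_1c_2=24$.}

\medskip

{\em Proof.} A non-zero polynomial of degree $n\leq3$ is not divisible by
$(1-y)^4$, so $\pi_1(X)$ is trivial by Theorem 3. The odd Betti numbers vanish
by Lemma 1. For $n=3$, identity (\ref{LW}) reads
\[
\frac92+\frac{b_2}2=\frac{2+2b_2}{4}+\frac16\int_Xc_1c_2 ,
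\]
whence $\Td(X)=\int_Xc_1c_2/24=1$. For $n=2$ it reads
$2=\int_X(c_1^2+c_2)/6=2\Td(X)$. For $n=1$ the manifold is a sphere. \qed

\medskip

The Todd genus of a compact almost complex manifold is an integer, and it is
multiplicative in coverings. So no non-trivial finite group acts freely by
symplectomorphisms on a semisimple manifold of dimension at most $6$.

The condition in Theorem 3 does not involve the symplectic form. In higher
dimensions it therefore excludes all symplectic forms on a given manifold at
once.

\medskip

{\bf Corollary.} {\em Let $X$ be semisimple of dimension $2n$.

(a) If $X$ is diffeomorphic to $M\times M'$ with $\dim M\leq6$, then $M$ is
simply connected.

(b) If $\pi_1(X)\neq1$, then $\tr\mu^2\leq(n/2-1)^2\,\dim H^*(X)$. In
particular $X$ is simply connected if $\dim X=8$ and $b_4\leq5$, or if
$\dim X=10$ and $b_4=1$.}

\medskip

{\em Proof.} (a) By Theorem 2 and the K\"unneth formula, the universal
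coverings of $M$ and $M'$ are compact and have no odd cohomology. For
$g\neq1$ in $\pi_1(M)\subset\pi_1(X)$, the polynomial $L_g$ is the product of
a non-zero polynomial of degree at most $3$ and the Poincar\'e polynomial of
the universal covering of $M'$. The latter is positive at $y=1$. This
contradicts Theorem 3.

(b) Let $S$ be the sum of the non-trivial isotypic components of $H^*(\tX)$,
and let $l=|\pi_1(X)|-1>0$. By multiplicativity of the Euler characteristic and
of (\ref{LW}),
\[
\dim S=l\,\dim H^*(X),\qquad \tr(\mu^2|S)=l\,\tr(\mu^2|H^*(X)).
\]
The space $S$ has no components of degree $0$ or $2n$, so $\mu^2\leq(n/2-1)^2$
on it. This gives the inequality. For $n=4$ it becomes
$8+2b_2\leq2+2b_2+b_4$, that is $b_4\geq6$. For $n=5$ it becomes
$25+9b_2+b_4\leq9(1+b_2+b_4)$, that is $b_4\geq2$. \qed

\medskip

{\em Example 3.} Let $M$ be an Enriques surface. The manifolds
$M\times\CC P^k$ have finite fundamental group, neither they nor their double
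coverings have odd cohomology, and their standard K\"ahler structures have Todd
genus $1$. By part (a), no symplectic form on them is semisimple, whatever its
deformation class and Chern classes.

\subsection{Concluding remarks.}

We expect that every semisimple symplectic manifold has Todd genus $1$. By
Theorem 2, this would imply that all of them are simply connected, since
$\Td(\tX)=|\pi_1(X)|\Td(X)$. Our method stops at dimension $6$ because the
genus $1$ potential detects only the second moment of the Betti numbers. The
constant maps of genus $g\geq2$ supply no further Chern numbers, since their
virtual dimension $(n-3)(1-g)$ is negative for $n>3$.

The first open case is dimension $8$. There Theorem 3 forces $L_g=(1-y)^4$ for
every $g\neq1$. Averaging over $\pi=\pi_1(X)$, we find that a counterexample
would have to satisfy
\[
b_2(\tX)+4=|\pi|\,(b_2(X)+4),\qquad b_4(\tX)-6=|\pi|\,(b_4(X)-6).
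\]
We do not know whether one exists.

\end{document}
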